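\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}
\newcommand{\RRR}{\mathbb R}\newcommand{\CCC}{\mathbb C}
\newcommand{\NNN}{\mathbb N}\newcommand{\TTT}{\mathbb T}
\newcommand{\e}{\varepsilon}\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}\newcommand{\s}{\sigma}\newcommand{\g}{\gamma}
\newcommand{\ii}{{\rm i}}\newcommand{\del}{\partial}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\VV}{\mathcal V}\newcommand{\sU}{\mathsf U}
\newcommand{\lo}{{\rm lo}}\newcommand{\hi}{{\rm hi}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ad}{ad}

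\begin{document}
\title{\textbf{Almost-periodic solutions to the NLS equation\\
with multiplicative potentials}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cauchy problem for the NLS equation on an interval, with Dirichlet
conditions, a multiplicative potential of finite regularity and a local nonlinearity.
We prove that, given \emph{any} small initial datum whose Fourier coefficients decay
like a large enough power, the solution is global and almost-periodic in time for most
choices of the potential. The nonlinearity is not smoothing and the potential is not
small. In particular, the equation has maximal invariant tori with polynomially
decaying actions.
\end{abstract}

\tableofcontents

%=====================================================================
\section{Introduction}\label{intro}

Near a non-degenerate elliptic equilibrium of a finite-dimensional Hamiltonian system,
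most motions are quasi-periodic. For a Hamiltonian PDE on a bounded domain one expects,
by analogy, most small solutions to be almost-periodic, that is uniform limits of
trigonometric polynomials in time. KAM theory for PDEs, starting with ref.~\cite{K87},
mainly provides finite-dimensional tori, and these fill a negligible part of the phase
space. To describe the solution issuing from a given datum, one has to control
infinitely many frequencies at once.

Usually this is done by adding a convolution potential to the equation, so that each
linear frequency becomes a free parameter while the eigenfunctions remain plane waves.
The potential which occurs in physics, however, acts by multiplication. Here we consider
\begin{equation}\label{nls}
\ii u_t=-u_{xx}+\VV(x)\,u+f(x,|u|^2)\,u ,\qquad x\in[0,\pi],\qquad u(0,t)=u(\pi,t)=0,
\end{equation}
the basic examples being $f=\pm|u|^2$ and $f=\pm|u|^4$. Equivalently, we study the odd
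solutions of the equation on the circle with an even potential.

Let us recall what is known about infinite-dimensional tori.
\begin{itemize}
\item For \emph{multiplicative potentials}, almost-periodic solutions were constructed by
Bourgain for the nonlinear wave equation \cite{B96}, and by P\"oschel for the NLS equation
with a smoothing nonlinearity \cite{P02}. In both cases the amplitudes decay at least
super-exponentially. For \eqref{nls} itself, the results we know of give either
finite-dimensional tori (see \cite{K87} and, recently, \cite{DJY}) or stability over
finite times \cite{BG,BeG}.
\item For \emph{convolution potentials}, Bourgain obtained maximal tori with Gevrey decay
\cite{B05}; see also \cite{GX,BMP1}. Cong lowered the decay to $e^{-\log^\varsigma n}$,
with $\varsigma>2$ \cite{Cong}, and Sobolev regularity was reached for sparse tori
\cite{BMP2}. Corsi, Gentile and Procesi allowed potentials of any finite regularity
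\cite{CGP}. With Biasco, they then showed that many Gevrey initial data give rise to
almost-periodic solutions \cite{BCGP}.
\item \emph{Without potential}, Bernier, Gr\'ebert and Robert constructed
infinite-dimensional tori on the circle \cite{BGR}, and Bernier and Procesi
full-dimensional ones \cite{BP}. Their actions decay super-exponentially, and the tori
are not typical.
\end{itemize}
Two questions are left open by these works. The first, pointed out in ref.~\cite{CGP},
is whether the NLS equation with a multiplicative potential and a local nonlinearity has
almost-periodic solutions. The second is Kuksin's problem \cite[Problem 7.1]{K04} on the
fate of maximal tori whose actions decay only as a power; recently Tong and Li showed
that such tori may fail to persist for a specially designed Diophantine multiplier
\cite{TL}. We answer both questions for \eqref{nls}, in the following form.

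\begin{quote}
\textit{Fix a small initial datum of sufficiently high finite regularity. Then, for most
potentials of the same regularity, the solution of \eqref{nls} is almost-periodic and
each of its actions is approximately constant for all times.}
\end{quote}

To be precise, fix $N\in\NNN$, $b>0$ and a real even $2\pi$-periodic function $\VV_0$
with Fourier coefficients $O(|m|^{-N})$. We consider the potentials
\begin{equation}\label{pot}
\VV(x)=\VV_0(x)+\sum_{m\ge1}V_m\cos mx ,\qquad
V=\{V_m\}_{m\ge1}\in\Omega:=\prod_{m\ge1}[-bm^{-N},bm^{-N}] ,
\end{equation}
and, as in ref.~\cite{CGP}, we endow $\Omega$ with the product of the normalized Lebesgue
measures, denoted by $\meas$. We assume that $f(x,y)=\sum_{k\ge1}f_k(x)y^k$, where the
$f_k$ are real, even and $2\pi$-periodic, and
\begin{equation}\label{hypf}
\sum_{k\ge1}r^k\sum_{m\in\mathbb Z}\jap{m}^N|\hat f_k(m)|<\infty
\quad\text{for some }r>0,\qquad \jap m:=\max\{1,|m|\}.
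\end{equation}
Let $\la_1<\la_2<\dots$ be the Dirichlet eigenvalues of $-\del_{xx}+\VV$, and $\phi_n$
the normalized eigenfunctions with $\phi_n'(0)>0$. We write $(\cdot,\cdot)$ for the scalar
product of $L^2(0,\pi)$. The torus $\TTT^\NNN$ carries the product topology.

\begin{theo}[\textbf{Main Theorem}]\label{main}
There is an absolute constant $N_0$ such that, for all $N\ge N_0$ and all $b,\VV_0,f$ as
above, there exists $\e_0>0$ with the following property. For all $\e\in(0,\e_0)$ and all
\[
W(x)=\sum_{n\ge1}W_n\sin nx,\qquad W_n\in\CCC,\qquad |W_n|\le n^{-N},
\]
there is a set $\mathcal C(\e,W)\subset\Omega$, with
$\meas\mathcal C(\e,W)\ge1-\e^{1/1000}$, such that for all $V\in\mathcal C(\e,W)$ there
are $\om\in\RRR^\NNN$ and a continuous map $U\colon\TTT^\NNN\to H^{N-1}(0,\pi)$ for which
\begin{enumerate}
\item $U(0)=\e W$, and $t\mapsto U(\theta+\om t)$ solves \eqref{nls} for all
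$\theta\in\TTT^\NNN$; in particular the solution with datum $\e W$ is global and
almost-periodic in $H^{N-1}$;
\item the frequencies $\om_n$ are rationally independent, and $|\om_n-\la_n|\le\e^{1/2}$;
\item setting $c_n=(W,\phi_n)$, one has
\begin{equation}\label{close}
\big|(U(\theta),\phi_n)-\e\,c_ne^{-\ii\theta_n}\big|\le\e^{6/5}n^{-N},
\qquad n\ge1,\quad\theta\in\TTT^\NNN .
\end{equation}
\end{enumerate}
The same holds if one prescribes a sequence $c$ with $|c_n|\le n^{-N}$, and takes
$W=\sum_nc_n\phi_n$.
\end{theo}

\begin{rmk}
The datum is not random and it satisfies no lower bound: it may be a trigonometric
polynomial. The background $\VV_0$ is arbitrary, and $b$ may be as large or as small as
one wishes.
\end{rmk}

\begin{coro}[\textbf{Maximal tori with polynomial decay}]\label{maximal}
If $c_n=n^{-N}$ for all $n$, then $U$ is a homeomorphism onto an invariant torus, on which
$\frac12\e^2n^{-2N}\le|(u,\phi_n)|^2\le2\e^2n^{-2N}$ for all $n\ge1$.
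\end{coro}

\begin{coro}[\textbf{Typical solutions}]\label{typical}
Let $\mu$ be any Borel probability measure on the set of data $W$ of Theorem~\ref{main}.
For almost every $V\in\Omega$, the $\mu$-measure of the set of $W$ such that the solution
with datum $2^{-j}W$ is almost-periodic tends to $1$ as $j\to\infty$.
\end{coro}

The proof is a KAM iteration centred at the initial datum. The convolution case suggests
no obvious route, for two reasons. First, the potential which moves the frequencies also
excites the high modes, so the range of $\la_n$ cannot be taken much larger than the
amplitude of the $n$-th mode. Second, for polynomially decaying amplitudes the
Diophantine conditions available in infinite dimension do not lead to a convergent
Bryuno sum. We impose no Diophantine condition at all. At each step we leave the resonant
terms in the perturbation, and we prove that, for most potentials, their total size in an
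$\ell^{1/10}$ quasi-norm is negligible. See Section~\ref{comments}.

Let us also state what is not proved. The constant $N_0$ is very large, and we do not
estimate it. The result concerns most potentials, not a single prescribed one. The
simplicity of the Dirichlet spectrum is essential, so general periodic solutions are not
covered.

%=====================================================================
\section{Functional setting and scheme of the proof}\label{setup}

Set $R_n:=n^{-N}$, $\|w\|_0:=\sum_n|w_n|$ and $\|w\|_N:=\sum_nn^N|w_n|$. Hamiltonians are
holomorphic in $w$ and $\bar w$, regarded as independent variables. Norms and gradients
then refer to the pair $(w,\bar w)$, and a point is \emph{real} if the two are complex
conjugate. The equations of motion are $\ii\dot w_n=\del_{\bar w_n}H$. For a function $g$
of the parameters we write
\[
\Delta g:=\frac{g(V)-g(V')}{\|V-V'\|_\infty},\qquad \Lip g:=\sup_{V\ne V'}|\Delta g| .
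\]
A \emph{box} is a product of intervals contained in $\Omega$.

\subsection{First step: passing to the eigenbasis}

Write $u=\epsilon\sum_nw_n\phi_n$, with $\epsilon=C_1\e$. Then \eqref{nls} has Hamiltonian
\begin{equation}\label{ham}
H=\sum_{n\ge1}\la_n(V)|w_n|^2+P(w,\bar w;V),
\end{equation}
and the datum is $v^0:=c/C_1$. The following result is proved in Appendix~\ref{spectrum}.

\begin{prop}\label{spec}
There are constants $C_0,C_1\ge1$, independent of $\e$ and $W$, such that the following
properties hold.
\begin{enumerate}
\item[\rm(H1)] $|\la_n-n^2|+\Lip\la_n\le C_0$ and $|\la_i-\la_j|\ge C_0^{-1}|i^2-j^2|$.
\item[\rm(H2)] Let $Q$ be a box with sides at most $C_0^{-1}$, let $K\ge1$, and let
$d\in[-1,1]^\NNN$ vanish for $n>K$. Then there is $h\in\RRR^\NNN$, with
$\|h\|_\infty\le C_0$ and $h_m=0$ for $m>C_0K$, such that
\[
\|\la(V+\tau h)-\la(V)-\tau d\|_\infty\le\tau/10
\quad\text{whenever }\tau>0\text{ and }V,V+\tau h\in Q .
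\]
\item[\rm(H3)] $P$ is real on real points and invariant under
$w\mapsto e^{\ii\alpha}w$. For $1\le B\le(C_0\epsilon)^{-1}$ it is holomorphic on
$\|w\|_0<B$, and there
\begin{gather*}
|P|+|\Delta P|\le C_0\epsilon^2B^4,\qquad
\|\nabla P\|_0+\|\Delta\nabla P\|_0\le C_0\epsilon^2B^3,\\
\|\nabla P\|_N\le C_0\epsilon^2B^2(B+\|w\|_N).
\end{gather*}
\item[\rm(H4)] $|v^0_n|\le R_n/2$ and $\|\Delta v^0\|_0\le C_0$.
\end{enumerate}
\end{prop}

No conservation of momentum appears among these properties.

\subsection{Second step: a KAM theorem for the Cauchy problem}

\begin{theo}[\textbf{Abstract Theorem}]\label{abs}
Let $N\ge N_0$, and let \eqref{ham} and $v^0$ satisfy {\rm(H1)--(H4)}. If $\epsilon$ is
small enough in terms of $N,b,C_0$, then there is a set of measure at least
$1-2\epsilon^{1/600}$ of parameters $V$ for which the following holds. There are
rationally independent $\om_n$, with $|\om_n-\la_n|\le2\epsilon^{17/20}$, and a continuous
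map $\Psi\colon\TTT^\NNN\to\ell^1$, such that $\Psi(0)=v^0$, each curve
$t\mapsto\Psi(\theta+\om t)$ is a solution, and
\begin{equation}\label{closeabs}
|\Psi_n(\theta)-v^0_ne^{-\ii\theta_n}|\le4\epsilon^{1/4}R_n .
\end{equation}
\end{theo}

Sections~\ref{norms} to~\ref{conv} contain the proof.

\subsection{Conclusion of the proof}

Set $U:=\epsilon\sum_n\Psi_n\phi_n$. By \eqref{closeabs}, and since the change of basis is
bounded on the weighted spaces (see Appendix~\ref{spectrum}), the sine coefficients of
$U$ are $O(n^{-N})$ uniformly in $\theta$. Hence $U$ is continuous with values in
$H^{N-1}$. By (H3), solutions are unique in $C(\RRR;\ell^1)$. Theorem~\ref{main} follows.

The bounds in Corollary~\ref{maximal} follow from \eqref{close}, which also shows that
the Fourier coefficient of $(U,\phi_n)$ along $e^{-\ii\theta_n}$ does not vanish. If
$U(\theta)=U(\theta')$, then uniqueness and the density of the line $\om\RRR$ in
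$\TTT^\NNN$ give $U(\theta+\cdot)=U(\theta'+\cdot)$. Thus $\theta_n=\theta_n'$ for all
$n$, so $U$ is injective on a compact space.

As to Corollary~\ref{typical}, the pairs $(V,W)$ with an almost-periodic solution form a
Borel set, because the flow is continuous in $\ell^1$. By Fubini's theorem, the
$\mu$-measure of the remaining data has mean at most $2^{-j/1000}$ with respect to $V$.
This is summable in $j$, and the assertion follows.

%=====================================================================
\section{A few comments on the strategy}\label{comments}

\subsection{The competition between amplitudes and parameters}

At a given step the modes $n\le K$ are \emph{tangential} and the others are
\emph{normal}. The normal modes have size about $a\approx K^{-N}$, and we work in a
neighbourhood of a $K$-dimensional torus in which the actions vary by about $a^2$. As in
refs.~\cite{B96,P02}, $K$ grows along the iteration.

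The tangential frequencies can be moved by at least an amount of order $a$, and we
accept divisors slightly smaller than that. Terms cubic in the distance from the torus
produce frequencies of order $a$, so they must be removed; the $3$-jet is also removed in
ref.~\cite{BGR}. Quartic terms produce frequencies of order $a^2$, and may be kept. The
whole argument takes place in the gap between $a$ and $a^2$. Cubic terms in three very
high modes are too many to be removed. We make them harmless by giving those modes the
radius $a^2$.

\subsection{Small divisors without a Diophantine condition}

We know the perturbation uniformly on a box of potentials of side $\g$. In this box a
given harmonic has a divisor smaller than $\delta$ with probability about $\delta/\g$.
There are too many harmonics to exclude all such events. However, Markov's inequality
shows that the resonant harmonics typically carry a fraction $\delta/\g$ of the sum of the
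$s$-th powers of the coefficients. Their $\ell^s$ quasi-norm is therefore smaller by a
factor $(\delta/\g)^{1/s}$, and for small $s$ this is enough to keep them in the
perturbation. The use of small powers is inspired by the fractional moment method of
localization theory \cite{AM,Imb}.

Other ingredients are borrowed as well. Expanding in $|w_n|^2-\xi_n$, without passing to
action-angle variables, is due to Bourgain \cite{B05}. Labelling the tori by the initial
data is the idea of ref.~\cite{BCGP}, although here the torus is adjusted at every step.
Tame estimates in normal form theory go back to ref.~\cite{BG}. Moving the frequencies
along the signs of the harmonic is a standard device \cite{P89}, and the identity for
squared eigenfunctions used in Appendix~\ref{spectrum} is classical \cite{PT}.

\subsection{Content of the paper}

In Section~\ref{norms} we introduce the norms. In Section~\ref{scale} we describe how they
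change when new modes become tangential. Section~\ref{step} contains the measure
estimates and the iterative step, and in Section~\ref{conv} we pass to the limit.

%=====================================================================
\section{Hamiltonians near a torus}\label{norms}

\subsection{Scales, cells and centres}

Set $q:=\sqrt N$ and $s:=1/10$. With a real number $K\ge1$, the \emph{scale}, we associate
\begin{equation}\label{par}
\s=K^{-N},\quad a=K^{3q-N},\quad \g=a^{6/5},\quad
x_n=a\max\{n^{-q},a\},\quad y_n=x_n/R_n,\quad r_n=64R_n .
\end{equation}
The next scale is $K_+:=K^{101/100}$, and the quantities attached to it carry the label
$+$. We set
\[
\vartheta:=a_+/a=a^{1/100},\qquad M:=a_+^{-1/q}.
\]

The letter $C$ denotes constants depending only on $N,b,C_0$. We write $A\prec B$ if
$A\le Ca^{-\kappa/q}B$, with $\kappa$ an absolute constant. Finitely many values of
$\kappa$ occur, and we choose $N_0$ so large that always $\kappa/q<10^{-3}$. Then we
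assume that $K$ is large in terms of $N,b,C_0$. One has
\begin{equation}\label{facts}
K^q\prec1,\qquad M\prec1,\qquad \s\le a\prec\s,\qquad
\sum_{n>K}R_n/x_n\le K^{1-2q} ,
\end{equation}
and $y_n$ is increasing, with $y_n\ge1$ for $n\ge K$.

\begin{defi}[\textbf{Cell and centre}]
A \emph{cell} at scale $K$ is a box whose $m$-th side is $[-bm^{-N},bm^{-N}]$ if this
interval has length at most $\g$, and has length in $[\g/2,\g]$ otherwise. A
\emph{centre} at scale $K$ on a box $Q$ is a map $v\colon Q\to\CCC^\NNN$ such that
\[
|v_n|\le\tfrac34R_n,\qquad |\Delta v|_K\le2C_0,\qquad\text{where }\quad
|w|_K:=\sum_n|w_n|\min\{1,(n/K)^N\}.
\]
\end{defi}

A centre at scale $K$ is also a centre at scale $K_+$. Each cell at scale $K$ splits, up
to a null set, into finitely many cells at scale $K_+$.

\subsection{The norms}

Fix a box $Q$ and a centre $v$. Set $\xi_n:=|v_n|^2$ and $J_n:=w_n\bar w_n-\xi_n$ for
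$n\le K$, and let $z:=(w_n,\bar w_n)_{n>K}$. For $\nu$ with integer components indexed by
$n\le K$, let $w^\nu$ be the product of the factors $w_n^{\nu_n}$ with $\nu_n>0$ and
$\bar w_n^{-\nu_n}$ with $\nu_n<0$. We consider series
\begin{equation}\label{series}
F=\sum_{\nu,m}F_{\nu,m}(z;V)\,w^\nu J^m ,
\end{equation}
and products are brought to this form through $w_n\bar w_n=\xi_n+J_n$. All Hamiltonians
below are real on real points and invariant under $w\mapsto e^{\ii\alpha}w$. All our
operations preserve these two properties.

Set $\|z\|_x:=\sum_{n>K}(|w_n|+|\bar w_n|)/x_n$ and $B_\rho:=\{\|z\|_x<\rho\}$.

\begin{defi}[\textbf{Norm of a Hamiltonian}]
Let $1\le\rho\le2$. For $g(z;V)$ holomorphic on $B_\rho$, let $|g|_\rho$ be the largest of
\begin{equation}\label{three}
\frac{\sup|g|+\g\sup|\Delta g|}{\s^2},\qquad
\sup\|\nabla g\|_x+\g\sup\|\Delta\nabla g\|_x,\qquad
\sup\frac{\|\nabla g(z)\|_N}{1+\|z\|_N}.
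\end{equation}
The suprema are over $V,V'\in Q$ and $z\in B_\rho$, with $\|z\|_N<\infty$ in the last one.
For a series \eqref{series} we set
\begin{equation}\label{snorm}
\|F\|_\rho^s:=\sum_{\nu,m}\Big(|F_{\nu,m}|_\rho\,(\rho\s^2)^{|m|}
\prod_{n\le K}(\rho r_n)^{|\nu_n|}\Big)^s ,
\end{equation}
where $|\cdot|$ denotes the $\ell^1$ norm of a multi-index.
\end{defi}

The quantity $\|\cdot\|_\rho^s$ is subadditive, and $\|F\|_\rho$ dominates the sum
\eqref{snorm} taken with $s=1$. For series whose coefficients $c(V)$ do not depend on $z$
we also use the \emph{scalar norm} $[\,\cdot\,]_\rho$. It is defined as in \eqref{snorm},
with $|c|_\g:=\sup|c|+\g\Lip c$ in place of $|\cdot|_\rho$. Since
$\Lip\xi_n\le CR_n^2/\s$ and $\g\ll\s$, we have $|\xi_n|_\g\le2R_n^2$. Hence
\begin{equation}\label{submult}
[\xi_n+J_n]_\rho^s\le(2R_n^2)^s+(2\s^2)^s\le r_n^{2s},\qquad n\le K ,
\end{equation}
so that reducing a product to the form \eqref{series} does not increase the norms.

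Let $\{F,G\}$ be the derivative of $F$ along the flow of $G$, and $\ad_GF:=\{F,G\}$.

\begin{lemma}\label{bracket}
If $1\le\rho'-d<\rho'\le\rho-1/K$, then
$\|\{F,G\}\|_{\rho'-d}\prec d^{-1}\|F\|_{\rho'}\|G\|_{\rho}$. Consequently, there is
$A\prec\|G\|_\rho$ such that
\begin{equation}\label{lie}
\|\ad_G^kF/k!\|_{\rho-2/K}\le A^k\|F\|_\rho,\qquad k\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Consider two terms $gw^\nu J^m$ and $g'w^{\nu'}J^{m'}$.

The tangential part of their bracket is a sum of at most $3K$ terms. Each is the product
of the two, divided by a factor $J_n$ or $w_n\bar w_n$ which it contains, and multiplied
by a number of modulus at most $(|\nu|+|m|)(|\nu'|+|m'|)$. The division costs at most
$\s^{-2}$, while $|gg'|_{\rho'}\le2\s^2|g|_{\rho'}|g'|_{\rho'}$. The decrease of the radii
absorbs the numerical factor at the price $CK/d$.

The normal part involves $\{g,g'\}=Dg\cdot X'$, where $X,X'$ are the Hamiltonian vector
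fields of $g,g'$. As $x_n\le a$, it is bounded by
$a^2|g|_{\rho'}|g'|_{\rho'}\prec\s^2|g|_{\rho'}|g'|_{\rho'}$. Its gradient is
$D\nabla g\cdot X'-D\nabla g'\cdot X$. Apply Cauchy's formula to
$\zeta\mapsto\nabla g(z+\zeta X'(z))$ on the circle $|\zeta|=\tau:=d/|g'|_{\rho'}$. For
$z\in B_{\rho'-d}$ we get $\|D\nabla g\cdot X'\|_x\le|g|_{\rho'}/\tau$ and
\[
\|D\nabla g\cdot X'\|_N\le\tau^{-1}|g|_{\rho'}\big(1+\|z\|_N+\tau\|X'\|_N\big)
\le2d^{-1}|g|_{\rho'}|g'|_{\rho'}(1+\|z\|_N).
\]
The other term is symmetric, and the difference quotients are treated by Leibniz's rule.

Summing the $s$-th powers and using \eqref{submult} gives the first assertion. To obtain
\eqref{lie}, apply it $k$ times with $d=1/(kK)$ and use $k^k\le e^kk!$.
\end{proof}

It is convenient to regard the $J_n$ as further independent coordinates. Let $D_\rho$ be
the ball of radius $\rho$ for the norm
\begin{equation}\label{extnorm}
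\max\Big\{\max_{n\le K}\frac{|w_n|}{r_n},\ \max_{n\le K}\frac{|\bar w_n|}{r_n},\
\max_{n\le K}\frac{|J_n|}{\s^2},\ \|z\|_x\Big\}.
\end{equation}
The Hamiltonian vector field $X_F$ extends to $D_\rho$ by setting, for $n\le K$,
\[
\dot w_n=-\ii(\del_{\bar w_n}+w_n\del_{J_n})F,\quad
\dot{\bar w}_n=\ii(\del_{w_n}+\bar w_n\del_{J_n})F,\quad
\dot J_n=\ii(w_n\del_{w_n}-\bar w_n\del_{\bar w_n})F .
\]
It is tangent to the \emph{leaf} $\{J_n=w_n\bar w_n-\xi_n\}$, which is the true phase
space. By Cauchy's estimates and $r_n\ge\s$, its norm \eqref{extnorm} on $D_{\rho-1/K}$ is
$\prec\|F\|_\rho$. So, if $\|G\|_\rho\le a^{1/2}$, the time-one map of $G$ is defined on
$D_{\rho-2/K}$. On the leaf, the composition of $F$ with this map is
$\sum_k\ad_G^kF/k!$.

\subsection{Homogeneous parts}

Let $\hat e_n$ denote $x_n$ times either of the two basis vectors of index $n$.

\begin{lemma}\label{multi}
Suppose that on $B_{1/2}$ the first two quantities in \eqref{three} are at most $1$, and
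that $\|\nabla g\|_N\le\Lambda+\|z\|_N$. Let $g^{(d)}$ be the homogeneous part of degree
$d\ge1$, and write $\nabla g^{(d)}(z)=T(z,\dots,z)$, with $T$ symmetric and
$(d-1)$-linear. For $n_1\ge\dots\ge n_{d-1}$, the vector
$T_{\mathbf n}:=T(\hat e_{n_1},\dots,\hat e_{n_{d-1}})$ satisfies
\[
\|T_{\mathbf n}\|_x+\g\|\Delta T_{\mathbf n}\|_x\le C^d,\qquad
\|T_{\mathbf n}\|_N\le C^d(\Lambda+y_{n_1}),
\]
where $y_{n_1}$ is omitted if $d=1$.
\end{lemma}

\begin{proof}
By Cauchy's formula $\nabla g^{(d)}$ obeys the same bounds as $\nabla g$. Set $k=d-1$. For
$k\ge1$, the polarization formula expresses $T_{\mathbf n}$ as $(4k)^k/k!$ times an
average of vectors $\pm\nabla g^{(d)}(z)$, with $z=(4k)^{-1}\sum_i\pm\hat e_{n_i}$. Such
$z$ satisfy $\|z\|_x\le1/4$ and $\|z\|_N\le y_{n_1}$.
\end{proof}

Conversely, since $B_\rho$ is an $\ell^1$ ball, a multilinear map is controlled by its
values on the vectors $\hat e_n$. Two consequences follow for a polynomial $g$ of degree
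at most $3$.
\begin{enumerate}
\item[(P1)] If each coefficient of $g$ is multiplied by some function $c(V)$ with
$|c|_\g\le A$, then $|g|_\rho$ is multiplied by at most $CA$.
\item[(P2)] If $c$ is the coefficient of a monomial of $g$ with indices
$m_1\ge\dots\ge m_d$, $d\ge1$, then
\[
|c|\,R_{m_1}\cdots R_{m_d}\le C|g|_\rho R_{m_1}^2 .
\]
\end{enumerate}
To get (P2), read off the component $m_1$ in the bound on $\|T_{\mathbf n}\|_N$, with
$\Lambda=1$, and use $y_{m_2}\ge1$ and $x_{m_3}\ge R_{m_3}$.

%=====================================================================
\section{Changing the scale}\label{scale}

The following remark lets us turn normal modes into tangential ones.

\begin{lemma}\label{open}
Let $g$ depend holomorphically also on at most $L$ further pairs $(w_n,\bar w_n)$, in the
polydisc of radius $\varrho$, with $L$ large. Suppose that $g$ satisfies bounds of the
type \eqref{three} uniformly on this polydisc. Suppose also that every monomial of degree
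$j$ in these variables, written in the form \eqref{series}, has scalar norm at most
$(C\varrho L^{-12})^j$. Then the sum \eqref{snorm} for the re-expanded series is bounded
by the same constant, times an absolute factor.
\end{lemma}

\begin{proof}
By Cauchy's formula, the coefficient of a monomial of degree $j$ obeys the bounds of $g$
multiplied by $\varrho^{-j}$. Moreover $(1-C^sL^{-12s})^{-2L}\le2$ for large $L$, because
$12s>1$.
\end{proof}

\begin{defi}[\textbf{Low and high terms}]
At scale $K_+$, the \emph{order} of a monomial of degree $d$ in $z$ and $|m|$ in $J$ is
$d+2|m|$. A monomial is \emph{high} if its order is at least $4$, or if $d=3$ and its
three normal indices all exceed $M$. Otherwise it is \emph{low}. Accordingly, we write
$P=P^\lo+P^\hi$.
\end{defi}

\begin{prop}\label{restrict}
Let $P$ be a Hamiltonian at scale $K$. If we re-expand it at scale $K_+$, with the same
box and the same centre, then
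\[
\|P^\lo\|_{+,\rho}\prec\vartheta^{-2}\|P\|_\rho,\qquad
\|P^\hi\|_{+,\rho}\prec\vartheta^{2}\|P\|_\rho .
\]
\end{prop}

\begin{proof}
\emph{New tangential modes.} Let $\varrho:=\s K_+^{12}$. For $K<n\le K_+$ one has
$x_n\ge x_{K_+}\ge\s K_+^{q}\ge8K_+\varrho$. Hence the polydisc of radius $\varrho$ in
these modes, times the ball $B_{1/2}$ in the modes $n>K_+$, is contained in $B_\rho$. On
this set we have
\[
1+\|z\|_N\le\Lambda+\|z'\|_N,\qquad \Lambda:=1+2K_+^{N+1}\varrho ,
\]
where $z'$ collects the modes $n>K_+$. Note that $\Lambda\le y_{K_+}$ and
$\Lambda\prec\vartheta^{-1}$.

For the new modes, $\rho r_n\le128\s$ and $|\xi_n|_\g\le2\s^2$. So Lemma~\ref{open}
applies with $L=K_+$, if for the moment we keep the weight $\rho\s^2$ for all the $J_n$.
We obtain a series whose coefficients $g(z')$ are multiples of functions satisfying the
hypotheses of Lemma~\ref{multi}. If these multiples are used in \eqref{snorm}, the sum is
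at most $C\|P\|_\rho^s$.

\emph{Shrinking the domain.} We claim that, for $g$ as in Lemma~\ref{multi},
\begin{equation}\label{claim}
|g^{(d)}|_{+,2}\prec C^d\vartheta^{d-2},\qquad d\ge0 .
\end{equation}
The ratio $\vartheta_n:=x_{+,n}/x_n$ is non-increasing, lies in
$[\vartheta^2,\vartheta]$, and equals $\vartheta^2$ for $n>M$. In particular $g^{(d)}$
and $\g\Delta g^{(d)}$ are bounded by $(C\vartheta)^d\s^2$ on the new ball. Since
$\s^2\prec\vartheta^{-2}\s_+^2$, this gives \eqref{claim} for the first quantity in
\eqref{three}.

For $d=1$ we have
$\|\nabla g^{(1)}\|_{x_+}\le\|\nabla g^{(1)}\|_N\le C\Lambda\prec\vartheta^{-1}$. Let now
$d\ge2$. As $\vartheta_n$ is non-increasing and $y_{+,n}$ is increasing, one has
\[
\frac1{x_{+,n}}\le\frac1{\vartheta_{n_1}}\Big(\frac1{x_n}+\frac{n^N}{y_{n_1}}\Big),
\]
the first summand being enough for $n\le n_1$ and the second for $n>n_1$. With the new
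normalization of the basis vectors, $T_{\mathbf n}$ is replaced by
$T^+_{\mathbf n}=\vartheta_{n_1}\cdots\vartheta_{n_{d-1}}T_{\mathbf n}$. Since
$\Lambda\le y_{n_1}$, Lemma~\ref{multi} yields
\begin{equation}\label{gain}
\|T^+_{\mathbf n}\|_{x_+}\le C^d\prod_{i\ge2}\vartheta_{n_i},\qquad
\|T^+_{\mathbf n}\|_N\le C^dy_{+,n_1}\prod_{i\ge2}\vartheta_{n_i}.
\end{equation}
Expand $z$ in the basis, and use $y_{+,n_1}\le\sum_iy_{+,n_i}$. On the new ball this gives
$\|\nabla g^{(d)}\|_{x_+}\le C^d\vartheta^{d-2}$ and
$\|\nabla g^{(d)}(z)\|_N\le C^d\vartheta^{d-2}\|z\|_N$. For the difference quotients a
cruder bound suffices: for all $d\ge1$,
\begin{equation}\label{gainlip}
\g_+\|\Delta T^+_{\mathbf n}\|_{x_+}\le
C^d\,\frac{\g_+}{\g}\,\vartheta^{-2}\prod_{i\ge1}\vartheta_{n_i}\le C^d\vartheta^{d-2},
\end{equation}
because $\g_+\le\vartheta\g$. This proves \eqref{claim}.

For the cubic monomials whose indices all exceed $M$, every $\vartheta_{n_i}$ equals
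$\vartheta^2$. Then \eqref{gain}, \eqref{gainlip} and the bound on the values give a norm
$\prec\vartheta^2$.

Finally, each factor $J_n$ gains $\s_+^2/\s^2\le\vartheta^2$. Thus the part of order $j$
has norm $\prec C^j\vartheta^{j-2}\|P\|_\rho$, and the assertion follows by summing over
$j$.
\end{proof}

%=====================================================================
\section{Small divisors and the iterative step}\label{step}

Let $S_0>0$ be small in terms of $C_0$. We say that a centre $v$ and a Hamiltonian
$H=Z+P$, with $Z=\sum_n\om_n|w_n|^2$, are \emph{admissible} on a cell at scale $K$, with
constants $\rho\in[3/2,2]$ and $S\le S_0$, if
\begin{equation}\label{adm}
\begin{gathered}
\|P\|_\rho\le a^{7/4},\qquad |\om_n-\la_n|+\Lip(\om_n-\la_n)\le S,\\
|v_n|\le(\tfrac12+S)R_n,\qquad|\Delta v|_K\le C_0+S .
\end{gathered}
\end{equation}
By (H1) we then have $|\om_n-n^2|\le C$ and $|\om_i-\om_j|\ge C^{-1}|i^2-j^2|$.

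\begin{prop}[\textbf{Iterative step}]\label{iter}
Let $(v,H)$ be admissible on a cell $Q$ at scale $K$. Then $Q$ contains cells at scale
$K_+$, of total relative measure at least $1-a^{1/300}$, on each of which the following
holds. There are $v_+$ and $H_+$ satisfying \eqref{adm} at scale $K_+$, with
$\rho_+=\rho-3/K_+$ and $S_+=S+a^{1/4}$, and a holomorphic map
$\Phi\colon D^+_{\rho_+}\to D_\rho$, such that
\begin{enumerate}
\item $\|\om_+-\om\|_\infty\le a^{17/10}$;
\item $\Phi$ maps the new leaf into the old one, is real and symplectic there, and
$\Phi(v_+)=v$;
\item at the real points of the leaf with $|w_n|\le\frac78R_n$ for all $n$ and
$|J_n|\le\s_+^2/4$ for $n\le K_+$, one has $H\circ\Phi=H_++{\rm const}$; moreover, there
$\Phi$ changes each $w_n$ by at most $a^{1/2}R_n$, and each $J_n$, $n\le K$, by at most
$a^{1/2}\s_+^2$.
\end{enumerate}
\end{prop}

The rest of the section is devoted to the proof. By Proposition~\ref{restrict},
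\begin{equation}\label{sizes}
\|P^\lo\|_{+,\rho}\prec a^{1.73},\qquad \|P^\hi\|_{+,\rho}\prec a^{1.77},
\end{equation}
and our goal is a remainder smaller than $a_+^{7/4}=a^{1.7675}$. From now on the words
tangential and normal refer to the scale $K_+$.

\subsection{Measure estimates}

A monomial has a tangential harmonic $\nu$ and a normal harmonic $\ell$. Here $\ell_n$ is
the number of factors $w_n$ minus the number of factors $\bar w_n$, for $n>K_+$. The
\emph{divisor} of the monomial is $\om\cdot(\nu+\ell)$.

\begin{lemma}\label{measure}
If $\nu\ne0$, $|\ell|\le3$ and $\delta>0$, the set
$E:=\{V\in Q:|\om\cdot(\nu+\ell)|\le\delta\}$ has relative measure at most
$CK_+\delta/\g$.
\end{lemma}

\begin{proof}
Take $h$ from (H2), with $K_+$ in place of $K$ and $d_n=\operatorname{sign}\nu_n$. When
one passes from $V\in Q$ to $V+\tau h\in Q$, the divisor increases by at least
\[
\tau|\nu|-\tau(|\nu|+3)\big(\tfrac1{10}+C_0S\big)\ge\tau/2 .
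\]
Therefore the translates $E+5i\delta h$, for $i=0,1,2,\dots$, are disjoint.

Only the sides of $Q$ with index $m\le C_0K_+$ are involved. They have length at least
$\g/2$, because $\g\ll\s_+$. Lengthen each of them by a factor $1+1/(C_0K_+)$. The volume
is multiplied by at most $e$, and the enlarged box contains at least $\g/(CK_+\delta)$ of
the translates.
\end{proof}

Fix $\delta:=a^{1.21}$, and consider the low monomials with $|\nu|\le K_+^2$. Let
$m_1\ge m_2\ge m_3$ be their normal indices, when present; recall that $m_3\le M$. The
tangential factors and the factor $m_3$ contribute at most $CM^2$ to the divisor. Hence,
if $m_1>M^3$ and the first two normal factors are not conjugate to each other,
\begin{equation}\label{large}
|\om\cdot(\nu+\ell)|\ge C^{-1}\max\{m_1,|m_1^2-m_2^2|\}\ge1 ,
\end{equation}
with $m_2:=0$ if there is only one normal factor. If the first two factors are conjugate,
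they do not contribute to $\ell$. So only the $O(M^9)$ harmonics $\ell$ supported in
$[1,M^3]$ can produce a small divisor.

\begin{defi}[\textbf{Resonant harmonic}]
Let $Q_+\subset Q$ be one of the cells at scale $K_+$. A harmonic $\nu$, with
$0<|\nu|\le K_+^2$, is \emph{resonant} for $Q_+$ if $|\om\cdot(\nu+\ell)|<\delta$ at some
point of $Q_+$, for some $\ell$ supported in $(K_+,M^3]$ with $|\ell|\le3$.
\end{defi}

On $Q_+$ these divisors vary by at most $CK_+^2\g_+\prec a^{1.212}$, which is less than
$\delta$. By Lemma~\ref{measure}, the cells for which a given $\nu$ is resonant have
relative measure $\prec\delta/\g=a^{1/100}$.

Let $P^\lo_\nu$ be the part of $P^\lo$ with harmonic $\nu$, and take its norm on the whole
of $Q$. Let $\Sigma(Q_+)$ be the sum of $\|P^\lo_\nu\|_{+,\rho}^s$ over the $\nu$ resonant
for $Q_+$. Its mean over the cells is $\prec a^{1/100}\|P^\lo\|_{+,\rho}^s$. We discard
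the cells on which $\Sigma(Q_+)>a^{1/200}\|P^\lo\|_{+,\rho}^s$. By Markov's inequality
they have relative measure $\prec a^{1/200}$, hence at most $a^{1/300}$. On each of the
remaining cells, the sum $P^{\rm res}$ of the resonant $P^\lo_\nu$ satisfies
\begin{equation}\label{res}
\|P^{\rm res}\|_{+,\rho}\le a^{1/20}\|P^\lo\|_{+,\rho}\prec a^{1.78},
\end{equation}
since $1/s=10$. We fix one such cell.

\subsection{The homological equation}

Write $P^\lo=P^{\rm fr}+P^{\rm res}+P^{\rm tail}+P^{\rm nr}$. Here $P^{\rm fr}$ contains
the monomials $1$, $J_n$ and $w_n\bar w_n$, the part $P^{\rm tail}$ contains those with
$|\nu|>K_+^2$, and $P^{\rm nr}$ is the rest. We have
\begin{equation}\label{tail}
\|P^{\rm tail}\|_{+,\rho-1/K_+}\le e^{-K_+/2}\|P^\lo\|_{+,\rho}\le a^2 .
\end{equation}
Up to a constant, $Z+P^{\rm fr}=\sum_n\om_{+,n}|w_n|^2$. By Lemma~\ref{multi},
$|\om_{+,n}-\om_n|_{\g_+}\prec a^{1.73}$. This gives item~1, and the bound \eqref{adm} on
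the new frequencies.

By the phase invariance, the monomials of $P^{\rm nr}$ with $\nu=0$ are of the form
$w_i\bar w_j$ with $i\ne j$. Their divisors are at least $C^{-1}|i^2-j^2|$. Thus all the
divisors $D$ of $P^{\rm nr}$ satisfy $|D|\ge\delta$ and $|1/D|_{\g_+}\le C/\delta$. Let
$\chi$ be obtained from $P^{\rm nr}$ by multiplying each coefficient by $\ii/D$. Then, by
(P1),
\begin{equation}\label{chi}
\{Z,\chi\}=-P^{\rm nr},\qquad \|\chi\|_{+,\rho}\prec A,\qquad A:=a^{0.52}.
\end{equation}

Let $\varphi^t$ be the flow of $\chi$. Up to a constant,
$H\circ\varphi^1=\sum_n\om_{+,n}|w_n|^2+\tilde P$, where
\[
\tilde P=P^\hi+P^{\rm res}+P^{\rm tail}
+\sum_{k\ge1}\frac{\ad_\chi^kP}{k!}-\sum_{k\ge1}\frac{\ad_\chi^kP^{\rm nr}}{(k+1)!} .
\]
The unbounded term $Z$ causes no difficulty. Indeed, by Lemma~\ref{flow} below, the flow
is differentiable for the norm $\sup_n|w_n|/R_n$, in which $Z$ is smooth. By \eqref{lie},
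the two sums have norm $\prec a^{2.25}$. With \eqref{sizes}, \eqref{res} and \eqref{tail},
we get
\begin{equation}\label{new}
\|\tilde P\|_{+,\rho-2/K_+}\prec a^{1.77},\qquad\text{hence}\qquad
\|\tilde P\|_{+,\rho-2/K_+}\le a_+^{7/4}.
\end{equation}

\subsection{Following the initial datum}

Let $\mathcal T$ be the convex set of the real points with $|w_n|\le R_n$ for all $n$ and
$|J_n|\le\s_+^2/2$ for $n\le K_+$. By \eqref{facts}, it lies in the closure of
$D^+_{1/2}$. We endow it with the norm
\[
|(w,J)|_*:=|w|_{K_+}+\s_+^{-1}\sum_{n\le K_+}|J_n| .
\]

\begin{lemma}\label{flow}
On $\mathcal T$, the vector field $X_\chi$ satisfies $|\dot w_n|\prec AR_n$ for all $n$,
and $|\dot J_n|\prec A\s_+^2$. For the norm $|\cdot|_*$, its Lipschitz constant is
$\prec A$ with respect to the point, and $\prec A\s_+/\g_+$ with respect to $V$.
\end{lemma}

\begin{proof}
The bounds on the tangential components are Cauchy's estimates. For the normal ones,
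evaluate the tangential variables and consider $\chi$ as a polynomial in $z$. By (P2),
\eqref{large} and $M\prec1$, its coefficients satisfy
\begin{equation}\label{entries}
|c|\,R_{m_1}\cdots R_{m_d}\prec A\,R_{m_1}^2\jap{m_1-m_2}^{-2},
\end{equation}
the last factor being absent if $d=1$. The index $m_3$ takes at most $M$ values. If we sum
\eqref{entries} over the monomials containing a given index $n$, we get a quantity
$\prec AR_n^2$. This is clear when $n$ is $m_1$ or $m_2$. When $n=m_3$ it follows from
$\sum_{m\ge n}R_m^2\le CMR_n^2$. Hence $|\dot w_n|\prec AR_n$. The same estimate holds at
complex points, so $X_\chi$ is analytic for the norm $\sup_n|w_n|/R_n$.

In the same way, \eqref{entries} bounds the Hessian in $z$. Its entries of type
$(m_1,m_2)$ are $\prec A\jap{m_1-m_2}^{-2}$. Those of type $(m,m_3)$, with
$m\in\{m_1,m_2\}$, are $\prec AR_m/R_{m_3}$, where $m_3\le\min\{m,M\}$. Thus the Hessian
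has norm $\prec A$ on $\ell^1$.

For the remaining derivatives, measure the tangential variables in the units $R_n$ and
$\s_+^2$, and measure $z$ in $\ell^1$ in the unit $\s_+$. Each of these units has
$|\cdot|_*$-norm $\s_+$. By \eqref{three} and $x_{+,n}\le a_+\prec\s_+$, a coefficient $g$
satisfies $|g|\le\s_+^2|g|_{+,\rho}$ and $\|\nabla g\|_0\prec\s_+|g|_{+,\rho}$. The same
holds for $\g_+\Delta g$. Therefore, by Cauchy's estimates in the tangential variables,
all the remaining derivatives of $X_\chi$ in these units are $\prec A$. So is
$\g_+\Delta X_\chi$. Summing over the at most $2K_+\prec1$ tangential components concludes
the proof.
\end{proof}

The centre $v$ corresponds to the point $(v,J=0)$ of the leaf, for all $V$. Define
$(v_+,e):=\varphi^{-1}(v,0)$, where $\varphi^{-1}$ is the flow at time $-1$. Then
$e_n=|v_{+,n}|^2-\xi_n$. By Lemma~\ref{flow} the orbit stays in $\mathcal T$, and
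Gronwall's lemma gives
\[
|v_{+,n}-v_n|\prec AR_n,\qquad
|\Delta(v_+-v)|_{K_+}\prec A\s_+/\g_+\le a^{0.3},\qquad |e_n|_{\g_+}\prec A\s_+^2 .
\]
Here we used $|\Delta v|_{K_+}\le2C_0\le\s_+/\g_+$. So $v_+$ satisfies \eqref{adm}.

It remains to express the Hamiltonian in terms of the new centre, which amounts to the
substitution $J_n\mapsto J_n+e_n$. Since $(|e_n|_{\g_+}/\s_+^2)^s\le a^{1/20}\ll1/K_+$, we
have $[J_n+e_n]_{\rho_+}\le(\rho-2/K_+)\s_+^2$. By \eqref{new}, the resulting series $P_+$
therefore satisfies $\|P_+\|_{+,\rho_+}\le a_+^{7/4}$.

Let $\Phi$ be the composition of three maps: the shift $J\mapsto J+e$, the flow
$\varphi^1$, and the map which forgets the coordinates $J_n$ with $n>K$. The first two
send $D^+_{\rho_+}$ into $D^+_\rho$. The third sends $D^+_\rho$ into $D_\rho$, because the
modes $n>K$ contribute at most $CK^{1-2q}+2\vartheta$ to $\|z\|_x$. Items~2 and~3 follow
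from the construction and from Lemma~\ref{flow}. Proposition~\ref{iter} is proved.

%=====================================================================
\section{Convergence and proof of Theorem \ref{abs}}\label{conv}

\subsection{The initial step}

Choose $K_0$ so that $a_0=\epsilon^{1/2}$. Split $\Omega$ into cells at scale $K_0$, and
take $v^0$ as the centre. On the polydisc of radius $K_0^{12}$ in the modes $n\le K_0$,
times $B_2$, we may apply (H3) with $B=CK_0^{13}\prec1$. There, the tangential modes
contribute at most $CK_0^{N+13}\prec a_0^{-1}$ to $\|w\|_N$. Moreover
$\|\cdot\|_x\le a_0^{-2}\|\cdot\|_0$ and $\s_0^{-2}\prec a_0^{-2}$. Hence the three
quantities \eqref{three} are $\prec\epsilon^2a_0^{-2}=a_0^2$. Lemma~\ref{open}, with
$L=K_0$ and $\varrho=K_0^{12}$, gives $\|P\|_2\le a_0^{7/4}$. So \eqref{adm} holds with
$\rho=2$ and $S=0$.

We now apply Proposition~\ref{iter} repeatedly, with $K_{j+1}=K_j^{101/100}$. This is
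possible because $\sum_j1/K_j$ and $\sum_ja_j^{1/4}$ tend to $0$ with $\epsilon$. The
parameters which are never discarded have measure at least
\[
1-\sum_ja_j^{1/300}\ge1-2\epsilon^{1/600}.
\]
For each of them we obtain centres $v^j$, Hamiltonians $H_j=Z_j+P_j$ with frequencies
$\om^j$, and maps $\Phi_{j+1}$ from the domain $D_{j+1}$ at scale $K_{j+1}$ to $D_j$. The
frequencies converge to a limit $\om$, and $\|\om-\om^j\|_\infty\le2a_j^{17/10}$.

\subsection{The limit torus}

Let $\Pi_j\colon D_j\to\ell^1$ be the map $\Phi_1\circ\dots\circ\Phi_j$, followed by the
projection on $(w,\bar w)$. It is holomorphic and bounded by $C$, uniformly in $j$. Since
$\rho_j\ge3/2$, it is $C$-Lipschitz on the unit ball of the norm \eqref{extnorm}. Set
\[
X_j(\theta):=\big((v^j_ne^{-\ii\theta_n})_{n\ge1},\,J=0\big),\qquad
\Psi^j:=\Pi_j\circ X_j .
\]
Each $\Psi^j$ is continuous on $\TTT^\NNN$, and $\Psi^j(0)=v^0$.

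By Proposition~\ref{iter} and \eqref{facts}, the points $\Phi_{j+1}(X_{j+1}(\theta))$ and
$X_j(\theta)$ are at distance at most $Ca_j^{1/2}$ in the norm \eqref{extnorm}. Hence
$\|\Psi^{j+1}-\Psi^j\|_0\le Ca_j^{1/2}$, and $\Psi^j$ converges uniformly to a continuous
map $\Psi$ with $\Psi(0)=v^0$.

Item~3 of Proposition~\ref{iter} applies to each map in the composition which defines
$\Psi^j$. Indeed, the accumulated displacement of $w_n$ is at most
$R_n\sum_ia_i^{1/2}\le2\epsilon^{1/4}R_n$. At scale $K_l$, that of the coordinates $J_n$
is at most $\sum_{i\ge l}a_i^{1/2}\s_{i+1}^2\le\s_l^2/4$. The same bound holds for
$|v^j_n-v^0_n|$ as for the displacement of $w_n$, and \eqref{closeabs} follows.

\subsection{The limit motions are solutions}

The curve $t\mapsto X_j(\theta+\om^jt)$ is an orbit of $Z_j$. Along it, $X_{P_j}$ has norm
at most $Ca_j^{7/4}$ in the sense of \eqref{extnorm}. On the leaf, the map $\Pi_j$ is
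symplectic and $H\circ\Pi_j=H_j+{\rm const}$. So it carries the vector field of $H_j$ to
that of $H$; along our curve both belong to $\ell^1$, since the coordinates are
$O(n^{-N})$. Therefore $w^j(t):=\Psi^j(\theta+\om^jt)$ satisfies
\[
\Big\|w^j(t)-e^{-\ii\la t}w^j(0)
+\ii\int_0^te^{-\ii\la(t-t')}\del_{\bar w}P(w^j(t'))\,dt'\Big\|_0\le C|t|a_j^{7/4}.
\]
As $j\to\infty$, $w^j(t)$ converges to $\Psi(\theta+\om t)$ in $\ell^1$, locally uniformly
in $t$. The limit is thus a solution.

Finally, fix a finitely supported integer vector $\nu\ne0$. If $\om\cdot\nu=0$, then
$|\om^j\cdot\nu|\le2|\nu|a_j^{17/10}$ for all $j$. For large $j$, Lemma~\ref{measure}
shows that this happens on a fraction at most $C|\nu|K_{j+1}a_j^{1/2}$ of each cell. This
fraction tends to $0$. After removing countably many null sets, the frequencies are
rationally independent. The proof of Theorem~\ref{abs} is complete.

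%=====================================================================
\appendix
\section{On the Dirichlet spectrum}\label{spectrum}

We prove Proposition~\ref{spec}. Here $C$ may depend also on $\VV_0$ and $f$.

\subsection{Eigenvalues and eigenfunctions}

The set $\Omega$ is compact for $\|\cdot\|_\infty$, and on it $V\mapsto\VV\in L^\infty$ is
continuous. The eigenvalues are simple and continuous, and
$|\la_n-n^2|\le\|\VV\|_\infty$. This gives the lower bound on the gaps in (H1).

Write $\phi_n=\sqrt{2/\pi}\sum_j\sU_{jn}\sin jx$. The matrix $\sU$ is orthogonal, and we
claim that
\begin{equation}\label{loc}
|\sU_{jn}|\le C\jap{j-n}^{-N}|j^2-n^2|^{-1},\qquad j\ne n .
\end{equation}
In the sine basis, multiplication by $\VV$ is a matrix $\mathsf V$ with
$|\mathsf V_{ij}|\le C\jap{i-j}^{-N}$. The eigenvalue equation reads
\[
\sU_{jn}=(\la_n-j^2)^{-1}\sum_i\mathsf V_{ji}\sU_{in}.
\]
For large $n$, consider it as an equation for the entries with $j\ne n$. Since
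$|\la_n-j^2|\ge|j^2-n^2|/2\ge n/2$, it is a contraction both on $\ell^2$ and for the norm
$\sup_j\jap{j-n}^N|\cdot|$. Hence the eigenvector is bounded in the latter norm, and
substituting this in the equation gives \eqref{loc}. For the finitely many remaining $n$,
argue in the same way with the entries $j\ge j_0$, for $j_0$ large.

By \eqref{loc}, $\sU$ and $\sU^T$ are bounded for the norms $\|\cdot\|_0$, $\|\cdot\|_N$
and $\sup_n|\cdot|/R_n$. Moreover, in the Wiener algebra, $\phi_n$ is bounded and differs
from $\pm\sqrt{2/\pi}\sin nx$ by $O(1/n)$.

For a variation $h$ of the parameters, set $\tilde h:=\sum_mh_m\cos mx$. Then
\[
\del_h\la_n=(\tilde h\phi_n,\phi_n),\qquad
\del_h\phi_n=\sum_{j\ne n}\frac{(\tilde h\phi_n,\phi_j)}{\la_n-\la_j}\,\phi_j .
\]
Since $\phi_n\phi_j$ is bounded in the Wiener algebra, one has
$|(\tilde h\phi_n,\phi_j)|\le C\|h\|_\infty$. Also $\sum_{j\ne n}|n^2-j^2|^{-1}\le C$. So
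$\la_n$ is Lipschitz, uniformly in $n$. Likewise $\sU$ and $\sU^T=\sU^{-1}$ are Lipschitz
as operators on $\ell^1$. This proves (H1) and, for $C_1$ large, (H4). If the sequence $c$
is prescribed, (H4) is trivial.

\subsection{The nonlinearity}

Set $g=\sum_nw_n\phi_n$ and $\bar g=\sum_n\bar w_n\phi_n$. Then
\[
P=\sum_{k\ge1}\frac{\epsilon^{2k}}{k+1}\int_0^\pi f_k\,(g\bar g)^{k+1}dx ,
\]
and $\del_{\bar w}P$ is $\sU^T$ applied to the sine coefficients of
$f(x,\epsilon^2g\bar g)g$, which is an odd function. For the weighted $\ell^1$ norms of
the Fourier coefficients one has
\[
\|g_1\cdots g_k\|_0\le\prod_i\|g_i\|_0,\qquad
\|g_1\cdots g_k\|_N\le k^N\sum_i\|g_i\|_N\prod_{l\ne i}\|g_l\|_0 .
\]
Together with \eqref{hypf} and the bounds on $\sU$, this gives (H3).

\subsection{Moving the eigenvalues}

The differential $L(V)$ of $\la$ has entries $L_{nm}=\int_0^\pi\phi_n^2\cos mx\,dx$. By
the estimates above, $V\mapsto L(V)$ is continuous in the operator norm of $\ell^\infty$,
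and
\begin{equation}\label{diff}
(Lh)_n=-\tfrac12h_{2n}+(Gh)_n,\qquad |(Gh)_n|\le C\|h\|_\infty/n .
\end{equation}

We show that the images under $L$ of the finitely supported sequences are dense in the
space $c_0$ of sequences tending to zero. Otherwise, there is a non-zero
$\alpha\in\ell^1$ such that the continuous function $\sum_n\alpha_n\phi_n^2$ is orthogonal
to $\cos mx$ for all $m\ge1$. This function is then constant, hence zero, since it
vanishes at $x=0$. Write $[g,g_1]:=gg_1'-g'g_1$, and let $\psi_j$ solve the same
differential equation as $\phi_j$, with $[\phi_j,\psi_j]=1$. Integrating by parts,
\[
\int_0^\pi\phi_n^2(\phi_j\psi_j)'\,dx=\frac12\int_0^\pi
\big(\phi_n\psi_j[\phi_n,\phi_j]+\phi_n\phi_j[\phi_n,\psi_j]\big)\,dx=\frac12\delta_{nj}.
\]
Indeed, for $n\ne j$ the integrand is the derivative of
$[\phi_n,\phi_j][\phi_n,\psi_j]/(\la_n-\la_j)$, which vanishes at both ends. Thus
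$\alpha=0$, a contradiction.

Fix $V^0\in\Omega$. Given $d$ as in (H2), define $h^0$ by $h^0_{2n}=-2d_n$ and
$h^0_{2n-1}=0$. Then $L(V^0)h^0=d+Gh^0$. By \eqref{diff}, the vector $Gh^0$ belongs to a
compact subset of $c_0$ which does not depend on $d$ and $K$. By density, there is a
finite family of finitely supported sequences which, for each $d$, contains some $h^1$
with $\|L(V^0)h^1+Gh^0\|_\infty\le1/20$.

The sequence $h=h^0+h^1$ is bounded by a constant and vanishes for $m>CK$. It satisfies
$\|L(V)h-d\|_\infty\le1/10$ for all $V$ in a neighbourhood of $V^0$, which does not depend
on $d$ and $K$. Finitely many such neighbourhoods cover $\Omega$, and any box with small
enough sides lies in one of them. Integrating along the segment from $V$ to $V+\tau h$
gives (H2). \qed

%=====================================================================
\end{document}
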